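# The log-rank conjecture holds for AND-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let f be any Boolean function on n bits, and let r be the real rank of the matrix f(x∧y). We prove that the deterministic communication complexity of f(x∧y) is O(log⁵ r), with no dependence on n. This settles the log-rank conjecture for AND-functions. The best previous bound, due to Knop, Lovett, McGuire and Yuan, was O(log⁵ r · log n). We also show that f has an AND-decision tree of depth O(log³ r · min{log⁴ r, log n}). This gives a lifting theorem for the one-bit AND gadget that is independent of n. As a corollary, the log-rank conjecture holds for every Boolean predicate of the meet in every finite lattice.

## 1. Introduction

Write D(F) for the deterministic communication complexity of a Boolean matrix F. The log-rank conjecture of Lovász and Saks [LS] asserts that D(F) is bounded by a polynomial in log r, where r is the real rank of F. The best general upper bound is O(√r) [Lov, ST]. There are matrices with D(F) = Ω(log² r) [GPW, Pab].

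Two central test cases are the compositions with a one-bit gadget: XOR-functions f(x⊕y) and *AND-functions*

$$f_\wedge(x,y)=f(x\wedge y),\qquad f:\{0,1\}^n\to\{0,1\}.$$

AND-functions include set disjointness and inner product. The matching query model is the *AND-decision tree*, which may query the conjunction of any set of variables. Let D^∧(f) be the least depth of such a tree computing f. Clearly D(f_∧) ≤ 2D^∧(f).

### Previous results

The conjecture for f_∧ was proved for monotone f by Lovász and Saks [LS], for symmetric f by Buhrman and de Wolf [BW], and for f of small alternating number by Lin and Zhang [LZ]. For arbitrary f, Knop, Lovett, McGuire and Yuan [KLMY] proved

$$D^\wedge(f)=O(\log^5 r\cdot\log n)\qquad\text{and}\qquad D^\wedge(f)=O(D(f_\wedge)^3\log n).$$

They left open whether the factor log n can be eliminated. Their bound is still the one quoted in 2026 [BBCDL, KMN+], and [KMN+] records that the conjecture remains unsolved for very sparse f.

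The factor log n can be polynomial in r, even after irrelevant and duplicate variables are removed. For example, take k address bits, and one data bit z_W for each nonempty W ⊆ {0,1}^k. On address u, output the AND of all z_W with u ∈ W. Here r = 3^k, while log n is about 2^k.

### New results

Throughout, f is nonconstant, r = rank(f_∧), logarithms are binary, and

$$L=\lceil\log(r+1)\rceil .$$

**Theorem 1 (log-rank for AND-functions).** D(f_∧) ≤ 100L⁵.

**Theorem 2 (decision trees and lifting).** D^∧(f) = O(L³ · min{L⁴, log(n+1)}). In particular,

$$\tfrac12 D(f_\wedge)\le D^\wedge(f)=O\big(D(f_\wedge)^7\big).$$

Together these give D(f_∧) = O(L³ · min{L², log(n+1)}), which improves the rank bound of [KLMY] for every n.

Independence of n also lets us return to the lattice setting of Lovász and Saks, who treated monotone predicates.

**Corollary 3.** Let Λ be a finite lattice and let φ: Λ → {0,1} be arbitrary. If the matrix (φ(a∧b))_{a,b∈Λ} has rank r, then its deterministic communication complexity is O(log⁵(r+1)).

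Along the way we improve two structural bounds of [KLMY]. Fractional monotone block sensitivity is O(L²) rather than O(L⁴), an improvement sought in [BJKM]. The nonconstant monomials of f have a hitting set of size O(L³) rather than O(L⁵).

We do not claim that the exponents 5 and 7 are optimal. The general conjecture and the XOR case remain open.

### Method and credits

The guiding idea comes from Gottlob and Malizia's work on hypergraph duality [GM]. They track the hyperedges compatible with a partial assignment. Either some step with a short label halves their number, or including all frequent vertices at once produces a witness. The state depends only on an unordered set of logarithmically many labels, so only quasipolynomially many states matter.

We apply this scheme to the hypergraph of monomials of f. Naming a vertex costs log n bits, so our labels must consist of *edges only*. Section 4 shows that including a few whole edges shrinks the compatible family by a constant factor. Section 5 proves a version of the frequent-vertex dichotomy in which a vertex is replaced by a set described by a few edges.

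We use several other known ideas:

- From [KLMY] we take the reduction from sparsity to degree, the device of setting shared variables to 1, and the elimination of monomials through a frequent variable.
- The double counting in Lemma 6 is in the style of Clarkson's sampling lemma [Cla].
- The rank-splitting step is that of Nisan and Wigderson [NW].
- Binary search along a chain of conjunctions is from Loff and Mukhopadhyay [LM].

Apart from linear algebra, the only external result needed is the following.

**Theorem (Nisan and Szegedy [NS]).** If h: {0,1}^k → {0,1} satisfies h(e_i) ≠ h(0) for all k unit vectors e_i, then k ≤ 2 deg(h)², where deg is the degree over the reals.

## 2. Preliminaries

Identify {0,1}ⁿ with the subsets of [n]. There is a unique expansion

$$f(z)=\sum_{M\subseteq[n]}c_M\,\mathbf 1[M\subseteq z].$$

The sets M with c_M ≠ 0 are the *monomials* of f. The matrix of f_∧ equals Wᵀ diag(c) W, where W_{M,z} = 1[M ⊆ z] is invertible. Hence f has exactly r monomials, as observed in [BW].

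For P ⊆ [n], put f_P(z) = f(P ∪ z). Let 𝓜_P consist of the monomials of f_P **together with ∅**, and put 𝓜 = 𝓜_∅. Members of 𝓜_P are disjoint from P.

The expansion of f_{P∪U} arises from that of f_P by replacing each monomial N by N∖U and collecting terms. Note that N∖U = N′∖U exactly when N△N′ ⊆ U. We use the following facts.

**(F1)** If P ⊆ P′, every member of 𝓜_{P′} equals N∖P′ for some N ∈ 𝓜_P. In particular, |𝓜_P| ≤ |𝓜| ≤ 2^L.

**(F2)** Let N ∈ 𝓜_P be nonempty, and suppose that N△N′ ⊄ U for every other N′ ∈ 𝓜_P. Then N∖U is a nonempty member of 𝓜_{P∪U}.

Indeed, taking N′ = ∅ shows that N∖U is nonempty, and no other term can cancel its coefficient.

**(F3)** Every nonempty N ∈ 𝓜_P contains a set B with f(P∪B) ≠ f(P).

To see this, take a minimal nonempty member B of 𝓜_P inside N. Its coefficient in f_P is f(P∪B) − f(P).

For a family Z of inputs, write Z[P] = {z ∈ Z : P ⊆ z}. Define the *compatible monomials* and their number by

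$$\mathrm{Com}(P,Z)=\{N\in\mathcal M_P\setminus\{\emptyset\}: Z[P\cup N]\neq\emptyset\},\qquad \ell(P,Z)=|\mathrm{Com}(P,Z)|.$$

**(F4)** If P ⊆ P′ and Z′ ⊆ Z, then ℓ(P′,Z′) ≤ ℓ(P,Z) ≤ r. If ℓ(P,Z) = 0, then f(z) = f(P) for all z ∈ Z[P].

For the first statement, (F1) writes each member of Com(P′,Z′) as N∖P′ with N ∈ Com(P,Z). For the second, no z ∈ Z[P] contains a nonempty monomial of f_P.

For the rest of the paper, set

$$K=8L^2 .$$

## 3. Some variable is frequent

**Lemma 4.** Fix P ⊆ [n]. Let B be a random subset of [n] that always satisfies f(P∪B) ≠ f(P). Then some variable belongs to B with probability greater than 1/K. By (F3), the same conclusion holds for any random nonempty member of 𝓜_P.

*Proof.* Suppose every variable belongs to B with probability at most 1/K. Put k = K/4 = 2L². Draw independent copies B₁,…,B_k of B, and define

$$h(y)=f_P\Big(\bigcup_{i:\,y_i=1}B_i\Big),\qquad y\in\{0,1\}^k .$$

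Then h is Boolean and h(e_i) ≠ h(0) for every i. Moreover, h is a linear combination of the functions

$$h_N(y)=\mathbf 1\Big[N\subseteq\bigcup_{i:\,y_i=1}B_i\Big],\qquad N\in\mathcal M_P.$$

The following ordinary decision tree computes h_N. At each node, let R be the part of N not covered by the blocks B_i for which y_i has been queried and found to be 1.

- If R = ∅, output 1.
- Otherwise let v be the least element of R. If no unqueried block contains v, output 0.
- Otherwise query y_i for the first unqueried block B_i containing v, and repeat.

Suppose this tree has depth at least L. Then there are distinct indices i₁,…,i_L and bits a₁,…,a_{L−1} such that, for each j ≤ L, the set

$$N\setminus\bigcup_{t<j:\ a_t=1}B_{i_t}$$

is nonempty and its least element belongs to B_{i_j}.

Fix the indices and the bits. That least element is determined by B_{i_1},…,B_{i_{j−1}}, and B_{i_j} is independent of these blocks. So all L conditions hold with probability at most K^{−L}. By a union bound, the tree has depth at least L with probability at most

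$$k^L\,2^{L-1}K^{-L}=2^{-L-1}.$$

Since |𝓜_P| ≤ 2^L, there is a choice of blocks for which all these trees have depth at most L−1. For that choice, deg(h) ≤ L−1. The Nisan–Szegedy theorem gives 2L² ≤ 2(L−1)², a contradiction. ∎

In the terminology of [KLMY], Lemma 4 says that the fractional monotone block sensitivity of f is less than 8L².

It also gives the hitting set bound. Repeatedly choose a variable that lies in more than a 1/K fraction of the nonempty monomials not yet hit. Since r(1−1/K)^{KL} < 1, this process stops after at most KL = 8L³ choices.

## 4. Proof of Theorem 1

We first show that in any large set of monomials, almost every member merges with some other monomial once the remaining members are set to 1.

**Lemma 5.** Let S be a set of nonempty members of 𝓜_P. For all but at most K members N of S, there is N′ ∈ 𝓜_P∖{N} with

$$N\triangle N'\subseteq\bigcup(S\setminus\{N\}).$$

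*Proof.* Let U be the set of variables that belong to at least two members of S. Then U ⊆ ⋃(S∖{N}) for every N ∈ S.

If N has no such partner N′, then by (F2) the set N∖U is a nonempty member of 𝓜_{P∪U}. The sets N∖U, for N ∈ S, are pairwise disjoint. The uniform distribution on K pairwise disjoint nonempty members of 𝓜_{P∪U} would contradict Lemma 4. ∎

**Lemma 6 (shrinking step).** Suppose Z[P] ≠ ∅. Then there is a set P′, the union of P and fewer than 2K members of 𝓜, such that

$$Z[P']\ne\emptyset\qquad\text{and}\qquad \ell(P',Z)\le\tfrac34\,\ell(P,Z).$$

*Proof.* For T ⊆ Com(P,Z), put P_T = P ∪ ⋃T. By (F1), P_T is the union of P and at most |T| members of 𝓜.

Call T *feasible* if Z[P_T] ≠ ∅. The empty set is feasible, and subsets of feasible sets are feasible. For feasible T, let

$$E(T)=\{N\in \mathrm{Com}(P,Z)\setminus T:\ T\cup\{N\}\text{ is feasible}\}.$$

We claim that

$$\text{every member of }\mathrm{Com}(P_T,Z)\text{ is a nonempty set of the form }N\setminus P_T\text{ with }N\in E(T).\tag{1}$$

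Indeed, by (F1) such a member equals N∖P_T for some N ∈ 𝓜_P. It is nonempty, so N ≠ ∅ and N ∉ T. It is compatible, so Z[P_T∪N] ≠ ∅. Thus N ∈ E(T).

Suppose no feasible set has size 2K. Take a maximal feasible T. Then |T| < 2K and E(T) = ∅, so ℓ(P_T,Z) = 0 by (1), and we take P′ = P_T.

Now suppose some feasible set has size 2K. Say that N ∈ E(T) *collides over T* if N△N′ ⊆ ⋃T for some N′ ∈ 𝓜_P∖{N}.

Consider the pairs (T,N) with T feasible, |T| = 2K−1 and N ∈ E(T). Via S = T∪{N}, they correspond bijectively to the pairs (S,N) with S feasible, |S| = 2K and N ∈ S. By Lemma 5 applied to each S, the monomial N collides over T in at least half of all these pairs. So there is a feasible T of size 2K−1 over which at least half of E(T) collides. Fix this T. Let e = |E(T)|, and let c ≥ e/2 be the number of colliding members.

Let N be a colliding member with N∖P_T ≠ ∅, and let N′ be its partner. Then N′∖P_T = N∖P_T. Consequently N′ is nonempty, N′ ∉ T, and P_T∪N′ = P_T∪N. So N′ also belongs to E(T), and it also collides.

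The c colliding members therefore give at most c/2 distinct nonempty sets N∖P_T. By (1),

$$\ell(P_T,Z)\le(e-c)+\frac c2\le\frac34\,e\le\frac34\,\ell(P,Z).$$

Take P′ = P_T. ∎

Let 𝒫 be the family of all unions of at most 48L³ members of 𝓜. Since ∅ ∈ 𝓜 and |𝓜| ≤ 2^L,

$$|\mathcal P|\le 2^{48L^4}.$$

**Proposition 7.** For every nonempty family Z of inputs, there is P ∈ 𝒫 such that Z[P] is nonempty and f is constant on Z[P].

*Proof.* Start from P = ∅ and apply Lemma 6 exactly 3L times. The resulting P is a union of at most 6KL = 48L³ members of 𝓜. It satisfies Z[P] ≠ ∅ and ℓ(P,Z) ≤ (3/4)^{3L} r < 1. Now apply (F4). ∎

### The protocol

We use the Frobenius rank inequality

$$\operatorname{rank}(AG)+\operatorname{rank}(GB)\le \operatorname{rank}(G)+\operatorname{rank}(AGB).$$

Write rk(X,Y) for the rank of f_∧ restricted to X×Y. Suppose f_∧ is constant on a nonempty rectangle X′×Y′ ⊆ X×Y. Letting A and B select the rows X′ and the columns Y′, we get

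$$\mathrm{rk}(X',Y)+\mathrm{rk}(X,Y')\le \mathrm{rk}(X,Y)+1.\tag{2}$$

The protocol runs in phases. At the start of a phase, both players know a rectangle X×Y containing their input (x,y). Let ρ be its rank.

Without communicating, both players carry out the following procedure, breaking ties by a fixed rule. Put X₁ = X and Y₁ = Y. For i = 1, 2, …, as long as X_i and Y_i are both nonempty:

1. Apply Proposition 7 to Z = {x′∩y′ : x′ ∈ X_i, y′ ∈ Y_i}, obtaining P_i ∈ 𝒫. The rectangle X_i[P_i] × Y_i[P_i] is nonempty, and f_∧ is constant on it.
2. By (2), one of the strips X_i[P_i] × Y_i and X_i × Y_i[P_i] has rank at most (ρ+1)/2. Call this strip R_i.
3. Delete R_i to obtain X_{i+1} × Y_{i+1}. That is, delete the rows X_i[P_i] in the first case, and the columns Y_i[P_i] in the second.

After step i, no remaining pair (x′,y′) satisfies P_i ⊆ x′∩y′. Hence the sets P_i are distinct, and there are at most |𝒫| steps.

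Alice now announces the step at which her row was deleted, or "never". Bob does the same for his column. This costs at most 2(48L⁴+1) bits.

At least one player announces a step, because the procedure ends only when all rows or all columns are gone. Let i be the earliest announced step. Then (x,y) ∈ R_i, and the players start the next phase with R_i.

The new rank ρ′ satisfies ρ′−1 ≤ (ρ−1)/2. So after L phases the rank is at most 1. A Boolean matrix of rank at most 1 is the indicator of a possibly empty rectangle, and two more bits determine its value. The total cost is at most

$$2L(48L^4+1)+2\le100L^5 .$$

This proves Theorem 1. ∎

## 5. Proof of Theorem 2

Put s = 2KL = 16L³. A *cell* is a set of the form

$$(A\triangle B)\setminus(M_1\cup\dots\cup M_s),\qquad A,B,M_1,\dots,M_s\in\mathcal M .$$

There are at most 2^{L(s+2)} ≤ 2^{18L⁴} cells. The next lemma replaces the frequent variable of Lemma 4 by a frequent cell, losing only a constant factor in frequency.

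**Lemma 8 (frequent cell).** Let 𝓛 be a nonempty family of nonempty members of 𝓜_P. Then there is a cell C such that C∖P is nonempty and is contained in at least |𝓛|/(6K) members of 𝓛.

*Proof.* Suppose not. Draw N₁,…,N_s independently and uniformly from 𝓛.

For each pair of distinct A, B ∈ 𝓜_P, define sets Q₀ ⊇ Q₁ ⊇ … ⊇ Q_s. Start with Q₀ = A△B. At step i:

- If Q_{i−1} ⊆ N_i, call step i *blocked* and put Q_i = Q_{i−1}.
- Otherwise put Q_i = Q_{i−1}∖N_i.

Every Q_i is nonempty. By (F1), and padding with ∅, every Q_i has the form C∖P for some cell C. The set Q_{i−1} is determined by N₁,…,N_{i−1}. So, by our supposition, step i is blocked with conditional probability less than 1/(6K), whatever the earlier samples were.

Therefore the probability that at least 2L steps are blocked for this pair is at most

$$\binom{s}{2L}(6K)^{-2L}\le\Big(\frac{\mathrm e\,s}{2L\cdot 6K}\Big)^{2L}=\Big(\frac{\mathrm e}{6}\Big)^{2L}<4^{-L}.$$

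There are fewer than 4^L pairs. So we can fix a sample for which every pair has fewer than 2L blocked steps.

Now include all frequent variables at once. Let U be the set of variables that lie in N_i for at least 2L indices i.

Consider any pair A, B and any variable v in its final set Q_s. This variable can lie in N_i only if step i was blocked, so v ∉ U. Since v ∈ A△B, we conclude that A△B ⊄ U for all distinct A, B ∈ 𝓜_P.

By (F2), each N_i∖U is then a nonempty member of 𝓜_{P∪U}. Every variable lies in N_i∖U for fewer than 2L = s/K indices i. Taking i uniformly at random from [s] contradicts Lemma 4. ∎

### The decision tree

Let 𝒞 be either the family of all cells or the family of the n singletons. In both cases the conclusion of Lemma 8 holds with some C ∈ 𝒞. For singletons this follows from Lemma 4. We show that

$$D^\wedge(f)\le 48L^3\,\lceil\log(|\mathcal C|+1)\rceil.\tag{3}$$

On input z, the algorithm maintains a pair (P,Z) with z ∈ Z[P]. Initially P = ∅ and Z is the family of all inputs. If ℓ(P,Z) = 0, the algorithm outputs f(P), which is correct by (F4). Otherwise it performs the following round.

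**Build a chain, without queries.** Put P₀ = P. While ℓ(P_j,Z) > 0, choose C_j ∈ 𝒞 such that C_j∖P_j is nonempty and is contained in at least a 1/(6K) fraction of the members of Com(P_j,Z). Put P_{j+1} = P_j ∪ C_j.

The sets C_j are distinct, since C_j ⊄ P_j while all earlier choices lie inside P_j. So the chain ends at some P_t with t ≤ |𝒞| and ℓ(P_t,Z) = 0.

**Search the chain.** Each test "P_j ⊆ z" is one AND query. Binary search finds the largest j with P_j ⊆ z using at most ⌈log(|𝒞|+1)⌉ queries.

If j = t, output f(P_t), which is correct by (F4). Otherwise continue with the pair (P_j, Z′), where

$$Z'=\{w\in Z: P_{j+1}\not\subseteq w\}.$$

The invariant z ∈ Z′[P_j] holds.

**Progress.** If N ∈ Com(P_j,Z) contains C_j∖P_j, then P_j∪N ⊇ P_{j+1}, and so N ∉ Com(P_j,Z′). Together with (F4), this gives

$$\ell(P_j,Z')\le\Big(1-\frac1{6K}\Big)\ell(P_j,Z)\le\Big(1-\frac1{6K}\Big)\ell(P,Z).$$

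After 6KL = 48L³ such rounds, the count is at most r·e^{−L} < 1. This proves (3).

The two choices of 𝒞 give depth O(L⁷) and O(L³ log(n+1)), respectively. Finally, a protocol of cost c partitions the matrix into at most 2^c constant rectangles, so r ≤ 2^c. Hence L = O(D(f_∧)), and D^∧(f) = O(D(f_∧)⁷). This proves Theorem 2. ∎

## 6. Proof of Corollary 3

We may assume that φ is nonconstant. By Möbius inversion, φ(a) = Σ_{u≤a} w(u) for a unique w: Λ → ℝ. Then

$$\varphi(a\wedge b)=\sum_{u\in\Lambda}w(u)\,\mathbf 1[u\le a]\,\mathbf 1[u\le b].$$

The matrix (1[u ≤ a])_{u,a} is invertible, so w has exactly r nonzero values.

Introduce one variable for each element of Λ. For z ⊆ Λ, define

$$f(z)=\varphi\Big(\bigwedge_{t\in\Lambda\setminus z}t\Big),$$

where the empty meet is the top element. Put M_u = {t ∈ Λ : u ≰ t}. An element u lies below the displayed meet exactly when M_u ⊆ z. Therefore

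$$f(z)=\sum_{u\in\Lambda}w(u)\,\mathbf 1[M_u\subseteq z].$$

The sets M_u are distinct, because u is the least element of Λ∖M_u. So f has exactly r monomials, and f_∧ has rank r.

Alice encodes a as x = Λ∖{a}, and Bob encodes b as y = Λ∖{b}. Then f(x∩y) = φ(a∧b), and Theorem 1 applies. ∎

In this reduction n = |Λ|. A bound containing a factor log n would therefore be no better than having Alice send her whole input.

## References

- **[BBCDL]** S. K. Bhattacharya, F. Byramji, A. Chattopadhyay, Y. Dahiya, S. Lovett. Quantum–classical equivalence for AND-functions. arXiv:2606.03249, 2026.
- **[BJKM]** F. Byramji, V. Jha, C. Kayal, R. Mittal. Relations between monotone complexity measures based on decision tree complexity. arXiv:2406.07859, 2024.
- **[BW]** H. Buhrman, R. de Wolf. Communication complexity lower bounds by polynomials. CCC 2001.
- **[Cla]** K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. J. ACM 42, 1995.
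- **[GM]** G. Gottlob, E. Malizia. Achieving new upper bounds for the hypergraph duality problem through logic. SIAM J. Comput. 47, 2018; arXiv:1407.2912.
- **[GPW]** M. Göös, T. Pitassi, T. Watson. Deterministic communication vs. partition number. FOCS 2015.
- **[KLMY]** A. Knop, S. Lovett, S. McGuire, W. Yuan. Log-rank and lifting for AND-functions. STOC 2021; arXiv:2010.08994.
- **[KMN+]** C. Kayal, R. Mittal, S. S. Nalli, M. Paraashar, K. Polisetty, J. Sarma, N. Saurabh. Bounds for hardness condensation in the query model. arXiv:2602.00754, 2026.
- **[LM]** B. Loff, S. Mukhopadhyay. Lifting theorems for equality. STACS 2019.
- **[Lov]** S. Lovett. Communication is bounded by root of rank. J. ACM 63, 2016.
- **[LS]** L. Lovász, M. Saks. Lattices, Möbius functions and communication complexity. FOCS 1988. Journal version: Communication complexity and combinatorial lattice theory. J. Comput. Syst. Sci. 47, 1993.
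- **[LZ]** C. Lin, S. Zhang. Sensitivity conjecture and log-rank conjecture for functions with small alternating numbers. arXiv:1602.06627, 2016.
- **[NS]** N. Nisan, M. Szegedy. On the degree of Boolean functions as real polynomials. Comput. Complexity 4, 1994.
- **[NW]** N. Nisan, A. Wigderson. On rank vs. communication complexity. Combinatorica 15, 1995.
- **[Pab]** C. Pabbaraju. Optimal unambiguous DNFs and Alon–Saks–Seymour. arXiv:2608.02533, 2026.
- **[ST]** B. Sudakov, I. Tomon. Matrix discrepancy and the log-rank conjecture. Mathematical Programming; preprint 2023.
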